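\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\linspan}{span}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bfn}{\mathbf n}
\newcommand{\bfe}{\mathbf e}
\newcommand{\rmd}{\mathrm d}
\newcommand{\clB}{\mathcal B}
\newcommand{\clC}{\mathcal C}
\newcommand{\clE}{\mathcal E}
\newcommand{\clG}{\mathcal G}
\newcommand{\clJ}{\mathcal J}
\newcommand{\clK}{\mathcal K}
\newcommand{\clM}{\mathcal M}
\newcommand{\clN}{\mathcal N}
\newcommand{\clO}{\mathcal O}
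\newcommand{\clS}{\mathcal S}
\newcommand{\clV}{\mathcal V}
\newcommand{\clW}{\mathcal W}
\newcommand{\clX}{\mathcal X}
\newcommand{\clY}{\mathcal Y}
\newcommand{\Vbc}{\mathcal V_{\rm bc}}
\newcommand{\VD}{\mathcal V_{\rm D}}
\newcommand{\ya}{y_{\mathtt a}}
\newcommand{\rto}{\rightsquigarrow}
\newcommand{\negl}{O(\lambda^{-\infty})}

\begin{document}
\title[Approximate controllability by low modes]{Approximate controllability by low modes for Euler and Navier--Stokes equations in arbitrary smooth bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider incompressible flows driven by finitely many actuators in an arbitrary smooth bounded domain of dimension two or three. The saturation hypothesis of the Agrachev--Sarychev method is replaced by rank conditions and a test at a single frequency. It follows that finitely many low modes give approximate controllability of the Euler equations. For the Navier--Stokes equations with no-slip boundary conditions, finitely many Stokes eigenfunctions and one more actuator suffice, for all viscosities at once. The criterion holds on an open and dense set of families of $7$ vector fields in dimension two, and of $13$ in dimension three. For the Euler equations we also obtain approximate controllability in Sobolev norms of any order.
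\end{abstract}
\maketitle

\section{Introduction}
An incompressible fluid fills a bounded connected open set $\Omega\subset\R^d$, $d\in\{2,3\}$, with boundary of class $\clC^\infty$ and outward unit normal $\bfn$. Nothing else is assumed on $\Omega$. The velocity $y$ solves
\begin{equation}\label{sys}
\tfrac{\p y}{\p t}-\nu\Delta y+(y\cdot\nabla)y+\nabla p=f+{\textstyle\sum_{k=1}^M}u_k(t)\Phi_k,\qquad\diver y=0,\qquad\bfn\cdot y|_{\p\Omega}=0,
\end{equation}
with $y(0)=y_0$. Here $f$ is a given force, $U=\{\Phi_1,\dots,\Phi_M\}$ is a fixed set of vector fields, the actuators, and $u(t)\in\R^M$ is the control. We treat three cases:
\begin{itemize}
\item[(E)] the Euler equations, $\nu=0$;
\item[(D)] the Navier--Stokes equations, $\nu>0$, with the no-slip condition $y|_{\p\Omega}=0$;
\item[(L)] the Navier--Stokes equations, $\nu>0$, with $d=2$ and the Lions condition $(\curl y)|_{\p\Omega}=0$.
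\end{itemize}

\subsection{Approximate controllability and saturating sets}
One wants to choose $U$ once and for all, independently of $\nu$, so that every state can be driven arbitrarily close to every other one. Agrachev and Sarychev \cite{AS05,AS06} reduced this to an algebraic property. Starting from $U$, the nonlinear term generates an increasing sequence of finite-dimensional spaces, and $U$ is called saturating if their union is dense. On the torus a few low Fourier modes are saturating.

Saturation is checked by explicit computation, which has tied the method to special geometries. Rodrigues \cite{Rod24} extended it to the 2D Euler equations in smooth bounded domains and found a saturating set for the disk. In \cite[Sect.~6]{Rod24} he asks about other domains, about stronger norms, and about the Navier--Stokes equations in a smooth domain under any boundary condition. For no-slip walls a sufficient condition was given by Shirikyan \cite{Shi06,Shi07}, but we know of no published example in which it is satisfied.

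\begin{question}\label{Q}
Given an arbitrary domain $\Omega$, does approximate controllability hold with a finite set of actuators independent of $\nu$, also in dimension three and with no-slip walls? Can the actuators be taken to be the low modes of the domain?
\end{question}

\subsection{Novelties}
We give a criterion that requires no computation of the saturating sequence (Theorem~\ref{T:crit}). It leads to a positive answer to Question~\ref{Q}, at the price of one extra actuator in case (D). In every domain the following holds.
\begin{itemize}
\item Finitely many modes of the Laplacian ($d=2$) or of the curl operator ($d=3$) control (E), and also (L) if $d=2$. Finitely many Stokes eigenfunctions $e_k$, together with the single force $\sum_k(e_k\cdot\nabla)e_k$, control (D) in the class of strong solutions. The number of modes depends only on $\Omega$ (Theorem~\ref{T:modes}).
\item The Stokes eigenfunctions can be replaced by any family from an open and dense set of families of $7$ fields if $d=2$, or $13$ fields if $d=3$ (Theorem~\ref{T:generic}).
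\item Finitely many polynomial forces control (E) in any prescribed Sobolev norm (Theorem~\ref{T:sobolev}).
\end{itemize}

\subsection{Idea of the proof}
The directions in which the state can be moved instantaneously form a space that is invariant under the Euler dynamics linearized at the actuators. The generators of these dynamics are skew-adjoint up to bounded terms. Hence the orthogonal projection onto the space commutes with them up to bounded terms. If the actuators separate points, this forces the projection to map a Gaussian wave packet almost to a wave packet with the same position and frequency. A projection has only the eigenvalues $0$ and $1$. So, by continuity in the frequency, if the space nearly contains the packets of \emph{one} large frequency, it nearly contains those of \emph{all} larger frequencies. The error then improves itself to infinite order. Finally, the averaged stresses of the high-frequency waves give the low frequencies.

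\subsection{Related literature}
Besides the disk, saturating sets are known for tori \cite{AS05,AS06,Shi06,Nsy10}, for the sphere \cite{AS08}, and for some closely related domains under Lions conditions, such as rectangles \cite{Rod06,PR19}. The paper \cite{AS08} also contains results for generic analytic two-dimensional domains under Lions conditions. Buffe, Duca, and Parada \cite{BDP26} recently obtained saturation on general compact manifolds, also by eigenfunctions, for scalar equations with power nonlinearities. They use a theorem of Stone--Weierstrass type for the algebra of functions, which does not apply to the nonlocal nonlinearity of \eqref{sys}. They also add one profile to recover both signs of a square, and our extra actuator plays the same role. For infinite-dimensional controls see \cite{Cor96,Gla00,CMSZ19}. For spatially localized actuators, which we do not consider, see \cite{Agr13,NR22,Ris25}.

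Several ingredients are borrowed. The cone of instantaneous directions comes from geometric control \cite{JK85,GHM18}, and the oscillating controls from \cite{AS06}. Linearization around a large fast flow is Coron's return method \cite{Cor96}, used with finite-dimensional forces in \cite{Ner21}. That commutator bounds force an operator to be microlocal is the principle of the Beals--Cordes theorems \cite{Bea77,Tay97}. We also use Gaussian beams \cite{Ral82}, a boundary layer corrector of the kind in \cite{TW96}, and the generation of stresses by oscillations, as in convex integration \cite{DS13}.

\subsection{Contents and notation}
The results are stated in Section~\ref{S:main}. The criterion is proved in Sections~\ref{S:fast} and~\ref{S:high}, and applied in Section~\ref{S:appl}. Section~\ref{S:final} discusses what remains open. Auxiliary lemmas are proved in the Appendix.

Function spaces are over $\Omega$, and $\clC^k=\clC^k(\overline\Omega)$. We write $Dg$ for the Jacobian matrix, $\mathfrak{sl}_d$ for the trace-free real matrices, and $\bfe_1,\dots,\bfe_d$ for the canonical basis. Further, $a\wedge b=a\otimes b-b\otimes a$ and $(\diver\Sigma)_i=\sum_j\p_j\Sigma_{ij}$. A \emph{rigid motion} is an affine field with skew-symmetric Jacobian. A smooth field is \emph{flat} if all its derivatives, including itself, vanish on $\p\Omega$. We fix $\rho\in\clC^\infty$, positive in $\Omega$ and equal to $\dist(\cdot,\p\Omega)$ near $\p\Omega$, and extend the normal by $\bfn=-\nabla\rho$. The symbol $\negl$ means $O(\lambda^{-k})$ for every $k$, as $\lambda\to\infty$.

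\section{Definitions and main results}\label{S:main}
Let $H=\{v\in L^2\mid\diver v=0,\ \bfn\cdot v|_{\p\Omega}=0\}$ and $\clV=H\cap\clC^\infty$. The Leray projection $\Pi$ onto $H$ is bounded in $L^4$ and in every $W^{k,2}$. Put
\[
B(y,v)=\Pi((y\cdot\nabla)v),\qquad\clB(g)v=B(g,v)+B(v,g).
\]
Let $\VD=\{v\in\clV\mid v|_{\p\Omega}=0\}$. By $\Vbc$ we denote the elements of $\clV$ that satisfy the boundary conditions of the case at hand. In the viscous cases $A=-\Pi\Delta$ is the corresponding Stokes operator, with form domain $V=H\cap W^{1,2}_0$ for (D) and $V=H\cap W^{1,2}$ for (L). We assume that $f\in\clC^\infty([0,\infty)\times\overline\Omega)$, $f(t)\in H$, and $U\subset\clV$. Then \eqref{sys} reads
\begin{equation}\label{evol}
\dot y+\nu Ay+B(y,y)=f+\eta,
\end{equation}
with $\eta(t)\in\linspan U$.

\begin{definition}\label{D:control}
The set $U$ \emph{controls} (D), or (L), if for all $\nu,T,\varepsilon>0$, all $f$, and all $y_0,\ya\in V$, there is $u\in\clC^\infty([0,T],\R^M)$ such that \eqref{sys} has a strong solution on $[0,T]$ and $|y(T)-\ya|_V<\varepsilon$.

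It \emph{controls} (E) \emph{in} $W^{m,2}$ if for all $T,\varepsilon>0$, all $f$, and all $y_0,\ya\in\clV$, there is such a $u$ for which \eqref{sys} has a smooth solution on $[0,T]$ and $|y(T)-\ya|_{W^{m,2}}<\varepsilon$.

It \emph{controls} (E) if the same holds with the norm of $H$, whenever the uncontrolled solution issued from $y_0$ stays smooth on $[0,T]$. This proviso is automatic if $d=2$, and holds for small $T$ if $d=3$.
\end{definition}

Elements of $\clV$ degenerate at the boundary, so we evaluate them with the weights
\[
\Lambda_\ell g=\rho^{-\ell}\bigl(g+\rho^{-1}(g\cdot\bfn)\bfn\bigr),\qquad\ell\in\{0,1\}.
\]
At interior points $\Lambda_\ell$ is an invertible matrix. Clearly $\Lambda_0g\in\clC^\infty$ for $g\in\clV$. If $g=\rho\tilde g\in\VD$, then $\diver g=0$ gives $g\cdot\bfn=\rho^2\diver\tilde g$, hence $\Lambda_1g\in\clC^\infty$. In both cases $|\Lambda_\ell g|_{\clC^0}\le C|g|_{\clC^2}$. We fix a point $x_*\in\Omega$.

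\begin{definition}
A finite set $G_0\subset\clV$, with span $\clG^0$, is \emph{separating} if the following holds with $\ell=0$, or if $G_0\subset\VD$ and it holds with $\ell=1$.
\begin{itemize}
\item[(S1)] The map $g\mapsto(g(x_*),Dg(x_*))$ sends $\clG^0$ onto $\R^d\times\mathfrak{sl}_d$.
\item[(S2)] For each $x\in\overline\Omega\setminus\{x_*\}$, the map $g\mapsto(g(x_*),\Lambda_\ell g(x))$ sends $\clG^0$ onto $\R^d\times\R^d$.
\end{itemize}
\end{definition}

For $\lambda\ge1$ and $z=(x_0,\theta)\in\R^d\times\R^d$ let
\[
\gamma_z(x)=(\lambda/\pi)^{d/4}\exp\bigl(i\lambda\theta\cdot(x-x_0)-\tfrac\lambda2|x-x_0|^2\bigr).
\]
Put $z_*=(x_*,\bfe_d)$. Fix a smooth $\chi_*\ge0$, equal to $1$ near $x_*$ and compactly supported in a ball contained in $\Omega$. The \emph{test fields} are the solenoidal fields
\[
v^\lambda_j=(i\lambda)^{-1}(\bfe_j\p_d-\bfe_d\p_j)(\chi_*\gamma_{z_*}),\qquad1\le j\le d-1.
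\]
For a finite set $E$ with $G_0\subset E\subset\clV$, let $\clE^\infty$ be the smallest linear space containing $E$ and invariant under $\clB(h)$ for all $h\in G_0$. Put
\[
\widehat E=E\cup\Bigl\{{\textstyle\sum_{h\in E}}B(h,h)\Bigr\}.
\]

\begin{theorem}\label{T:crit}
Consider one of the cases {\rm(E), (D), (L)}. Let $m\ge3$ be an integer and let $G_0\subset\Vbc$ be separating. There is $\lambda_0=\lambda_0(\Omega,m,G_0)$ such that $\widehat E$ controls the system for every finite $E$, $G_0\subset E\subset\clV$, with the following properties.
\begin{itemize}
\item[\rm(T1)] For one value $\lambda\ge\lambda_0$ and all $j\le d-1$, \ $\dist_{W^{m+1,2}}(v_j^\lambda,\clE^\infty+i\clE^\infty)<\frac14\lambda^{m+1}$.
\item[\rm(T2)] No nonzero rigid motion in $H$ is orthogonal to $E$.
\end{itemize}
Small $\clC^{m+2}$ perturbations of $G_0$ (within $\VD$ if $\ell=1$) are separating, with the same $\lambda_0$.
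\end{theorem}

Condition (T2) is void unless $\Omega$ has a continuous rotational symmetry. For (E) it is necessary, by conservation of angular momentum.

The \emph{no-slip modes} $e_1,e_2,\dots$ are the eigenfunctions of $A$ in case (D). The \emph{slip modes} $s_1,s_2,\dots$ are defined as follows. If $d=2$, then $s_k=\nabla^\perp\psi_k$, where the $\psi_k$ are the eigenfunctions of the Dirichlet Laplacian. If $d=3$, let $H_\Sigma$ be the orthogonal complement in $H$ of the curl-free elements of $H$. The operator $\curl$, with domain $\{v\in H_\Sigma\mid\curl v\in H_\Sigma\}$, is self-adjoint in $H_\Sigma$ with compact inverse \cite{YG90}, and the $s_k$ are its eigenfields. In both dimensions $B(s_k,s_k)=0$.

\begin{theorem}\label{T:modes}
For every $\Omega$ there is $N_0$ such that, for all $N\ge N_0$,
\begin{itemize}
\item[\rm(a)] the set $\{s_1,\dots,s_N\}$ controls {\rm(E)} and, if $d=2$, also {\rm(L)};
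\item[\rm(b)] the set $\{e_1,\dots,e_N,\sum_{k\le N}B(e_k,e_k)\}$ controls {\rm(D)} and {\rm(E)}.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T:generic}
Let $N=7$ if $d=2$ and $N=13$ if $d=3$. For every $\Omega$, the families $E\in(\VD)^N$ such that $\widehat E$ controls both {\rm(D)} and {\rm(E)} contain a set that is open and dense in the $\clC^\infty$ topology.
\end{theorem}

\begin{theorem}\label{T:sobolev}
Let $(\Phi_k)_{k\ge1}\subset\clV$ span a $\clC^\infty$-dense subspace of $\clV$, and let $E_N=\{\Phi_1,\dots,\Phi_N\}$. For every $m\ge3$ and all large $N$, the set $\widehat E_N$ controls {\rm(E)} in $W^{m,2}$. If the $\Phi_k$ are the Leray projections of the monomial vector fields, the actuators are thus finitely many polynomial forces and one additional force.
\end{theorem}

\section{Proof of Theorem~\ref{T:crit}: instantaneous directions}\label{S:fast}

\subsection{Auxiliary results}
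\subsubsection{Solutions}
In case (E) the state space $X$ is $\clV$ with the norm of $W^{m,2}$. Data in $X$ have a unique local solution with values in $\clV$. It continues as long as its $X$-norm is bounded, and it is global if $d=2$ \cite{Kat67,Tem75,Fer93}.

In cases (D) and (L) we take $X=H\cap L^4$, with the norm of $L^4$. There $-A$ generates an analytic semigroup \cite{Gig81,Miy80}, and the equation
\begin{equation}\label{duh}
y(t)=e^{-\nu(t-t_0)A}y(t_0)+\int_{t_0}^te^{-\nu(t-s)A}\bigl(f+\eta-B(y,y)\bigr)\,\rmd s
\end{equation}
has a unique local solution. It continues as long as its $X$-norm is bounded, and it is global if $d=2$. For bounded $\eta$ it is the strong solution when $y(t_0)\in V$. If $\eta=0$ and $t>t_0$, then $y(t)\in\Vbc$, and $y(t)$ depends continuously in $V$ on $(t_0,y(t_0))\in\R\times X$. See \cite{GM85,Miy80,Soh01}.

In the next lemma the forces may contain finitely many Dirac masses in time, that is, prescribed jumps of the state.

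\begin{lemma}\label{L:stab}
Let $I_n\subset[0,T]$ be closed intervals, $\eta_n$ forces, and $\bar y_n\colon I_n\to X$.
In case {\rm(E)} assume that $\bar y_n$ is bounded in $L^1(I_n,W^{m+1,2})$ and solves \eqref{evol} up to an error tending to $0$ in $L^1(I_n,W^{m,2})$. In cases {\rm(D), (L)} assume that $\bar y_n$ is bounded in $L^\infty(I_n,X)$ and solves \eqref{duh} up to an error tending to $0$ uniformly in $X$.

Let $y_n$ be solutions with force $\eta_n$ such that $|y_n-\bar y_n|_X\to0$ at the initial time. Then $y_n$ exists on $I_n$ for large $n$, and $\sup_{I_n}|y_n-\bar y_n|_X\to0$.
\end{lemma}
See Appendix~\ref{A:stab} for the proof.

\subsubsection{The linearized Euler dynamics}
For $g\in\clV$ we extend $\clB(g)$ to fields that need not be solenoidal:
\[
L_gv=(g\cdot\nabla)v+R_gv,\qquad R_gv=Dg\,\Pi v+(Dg)^\top(v-\Pi v).
\]
Since $L_g\nabla q=\nabla(g\cdot\nabla q)$, we have $\Pi L_g=\clB(g)\Pi$. The flow of $g$ consists of diffeomorphisms of $\overline\Omega$, and $R_g$ is bounded in $L^4$ and in each $W^{k,2}$. So $L_g$ generates a strongly continuous group in each of these spaces, and this group preserves $\clC^\infty$. We write $e^{\sigma\clB(g)}$ for the restriction of $\Pi e^{\sigma L_g}$ to solenoidal fields. It solves $\dot v=\clB(g)v$, and by uniqueness
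\begin{equation}\label{intertw}
\Pi e^{\sigma L_g}=e^{\sigma\clB(g)}\Pi.
\end{equation}

For $h\in\Vbc$ let $\Psi_\sigma$ be the flow of $\dot v=-\clB(h)v-\nu Ah$, where $\nu Ah=0$ in case (E). It is a group of continuous affine maps of $X$, with linear parts $e^{-\sigma\clB(h)}$.

\begin{lemma}\label{L:return}
Let $h,y_0\in\Vbc$, $\alpha\in\clC_c^\infty(0,1)$, and $\sigma=\int\alpha$. For small $\delta>0$, the solution of \eqref{evol} with
\[
y(t_0)=y_0,\qquad\eta(t_0+\delta s)=\delta^{-2}\bigl(\alpha'(s)h+\alpha(s)^2B(h,h)\bigr)
\]
exists on $[t_0,t_0+\delta]$, and $y(t_0+\delta)\to\Psi_\sigma y_0$ in $X$ as $\delta\to0$.
\end{lemma}
See Appendix~\ref{A:return} for the proof.

\subsection{The cone of instantaneous directions}
Fix $U$, $\nu$, and $f$. Consider all points $(t,y(t))$, $t\ge t_0$, on solutions of \eqref{evol} with $y(t_0)=y_0$ and with piecewise continuous $\eta$ valued in $\linspan U$. We write $(t_0,y_0)\rto(t_1,y_1)$ if $(t_1,y_1)$ is in the closure of this set in $[0,\infty)\times X$. By Lemma~\ref{L:stab}, endpoints depend continuously on $(t_0,y_0)$ when the control is shifted along with $t_0$. Hence $\rto$ is transitive. Put
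\[
\clK=\{w\in\clV\mid(t,y)\rto(t,y+sw)\text{ for all }t\ge0,\ s\ge0,\ y\in X\},\qquad\clW=\clK\cap(-\clK).
\]
Then $\clK$ is a convex cone and $\clW$ is a linear space. Both are closed in $\clV$ for the norm of $X$, hence for that of $W^{m,2}$.

\begin{proposition}\label{P:fast}
The following holds.
\begin{itemize}
\item[\rm(a)] $U\subset\clW$.
\item[\rm(b)] If $y$ solves \eqref{evol} on $[t_0,t_1]$, with $\eta$ continuous and valued in a finite-dimensional subspace of $\clW$, then $(t_0,y(t_0))\rto(t_1,y(t_1))$.
\item[\rm(c)] If $w\in\clW$, then $-B(w,w)\in\clK$.
\item[\rm(d)] If $h\in\clW\cap\Vbc$ and $B(h,h)\in\clW$, then $\clW$ is invariant under $e^{\sigma\clB(h)}$, $\sigma\in\R$, and under $\clB(h)$.
\end{itemize}
\end{proposition}
Note that in (c) the field $w$ need not satisfy the viscous boundary condition.

\begin{proof}
(a) For $w\in\clV$, apply Lemma~\ref{L:stab} to $\bar y=y_0+\tau^{-1}(t-t_0)w$ on $[t_0,t_0+\tau]$. We find that
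\begin{equation}\label{kick}
\text{the constant force $\tau^{-1}w$ gives }y(t_0+\tau)\to y_0+w\text{ in $X$, as }\tau\to0.
\end{equation}
Now take $w\in\linspan U$.

(b) Take a fine partition $(\tau_i)$ of $[t_0,t_1]$ and replace $\eta$ by the jumps $\int_{\tau_{i-1}}^{\tau_i}\eta\in\clW$ at the times $\tau_i$. The new trajectory consists of free arcs and jumps in $\clW$, so its ends are related by $\rto$. By Lemma~\ref{L:stab} it converges to $y$ as the mesh tends to $0$. Here we take $\bar y(t)=y(t)-\int_{\tau_{i-1}}^t\eta$ on $[\tau_{i-1},\tau_i)$ in case (E), and $\bar y=y$ in the viscous cases.

(c) Since $w$ can be rescaled, it suffices to show that $(t_0,y_0)\rto(t_0,y_0-B(w,w))$. We shift time so that $t_0=0$.

In case (E), the function $\bar y=y_0+\tau^{-1/2}w-\tau^{-1}tB(w,w)$ solves the free equation on $[0,\tau]$ with an error $O(\tau^{-1/2})$, so Lemma~\ref{L:stab} applies. We jump by $\tau^{-1/2}w$, wait for the time $\tau$, jump back, and let $\tau\to0$.

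In the viscous cases fix a small $\tau$, and let $v$ be the solution on $[0,\tau]$ issued from $y_0$ with the force $-\tau^{-1}B(w,w)$. By \eqref{kick} it is enough to prove $(0,y_0)\rto(\tau,v(\tau))$. For $K\in2\pi\tau^{-1}\mathbb N$ put
\[
\zeta=(2/\tau)^{1/2}\sin(Kt)w,\qquad\eta=\dot\zeta,\qquad\bar y=v+\zeta.
\]
The error of $\bar y$ in \eqref{duh} is
\[
\Bigl(\zeta(t)-\int_0^te^{-\nu(t-s)A}\dot\zeta\,\rmd s\Bigr)+\int_0^te^{-\nu(t-s)A}\Bigl((\tfrac2\tau)^{1/2}\sin(Ks)\clB(w)v-\tfrac1\tau\cos(2Ks)B(w,w)\Bigr)\rmd s.
\]
Both terms tend to $0$ uniformly in $X$ as $K\to\infty$. For the first one, we have
\[
\int_0^te^{-\nu(t-s)A}K\cos(Ks)w\,\rmd s=\operatorname{Re}\bigl[(e^{iKt}-e^{-\nu tA})K(iK+\nu A)^{-1}w\bigr],
\]
and $K(iK+\nu A)^{-1}w\to-iw$ in $L^4$, because $A$ is sectorial and densely defined. For the second one, the integral operator is bounded from $\clC([0,\tau],V')$ into $\clC([0,\tau],X)$, by \eqref{smooth} below. So we may replace $\clB(w)v$ and $B(w,w)$ by functions in $\clC^1([0,\tau],\mathrm D(A^2))$, and integrate by parts. Since $\bar y(\tau)=v(\tau)$, the claim follows from Lemma~\ref{L:stab} and (b).

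(d) By Lemma~\ref{L:return} and (b), $(t,y)\rto(t,\Psi_\sigma y)$ for all $y\in\Vbc$ and $\sigma\in\R$. This extends to $y\in X$: the free evolution enters $\Vbc$ instantly, and $\Psi_\sigma$ is continuous. For $w\in\clW$ we get
\[
(t,y)\rto(t,\Psi_\sigma y)\rto(t,\Psi_\sigma y+w)\rto\bigl(t,\Psi_{-\sigma}(\Psi_\sigma y+w)\bigr)=(t,y+e^{\sigma\clB(h)}w).
\]
Thus $e^{\sigma\clB(h)}\clW\subset\clW$. As $\clW$ is closed, we may differentiate at $\sigma=0$.
\end{proof}

Now let $U=\widehat E$. For $h\in E$ we have $-B(h,h)\in\clK$, and also
\[
B(h,h)={\textstyle\sum_{g\in E}}B(g,g)-{\textstyle\sum_{g\in E\setminus\{h\}}}B(g,g)\in\clK.
\]
So $B(h,h)\in\clW$. Consequently,
\begin{equation}\label{inv}
\clW\text{ is invariant under $e^{\sigma\clB(h)}$ and $\clB(h)$ for }h\in E\cap\Vbc,\quad\text{and}\quad\clE^\infty\subset\clW.
\end{equation}

\section{Proof of Theorem~\ref{T:crit}: high frequencies and conclusion}\label{S:high}
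The main step is the following result. Its proof uses only \eqref{inv} and the hypotheses on $G_0$ and $E$.

\begin{proposition}\label{P:high}
There is $\lambda_0$, as in Theorem~\ref{T:crit}, such that {\rm(T1)} implies the following. For all $c\in\clC_c^\infty(\Omega,\C^d)$ and $\theta\in\R^d\setminus\{0\}$,
\[
\dist_{W^{m+1,2}}\bigl(\Pi(c\,e^{i\lambda\theta\cdot x}),\clW+i\clW\bigr)=\negl.
\]
\end{proposition}

\subsection{The projection and its commutators}
Let $n=m+1$ and $\clX=W^{n,2}(\Omega,\C^d)$, with $\|v\|^2=\sum_{|\alpha|\le n}|\p^\alpha v|_{L^2}^2$. Let $W$ be the closure in $\clX$ of $\{v\in\clC^\infty\mid\Pi v\in\clW+i\clW\}$. It contains all smooth gradients. By \eqref{intertw} and \eqref{inv} it is invariant under $e^{\sigma L_h}$, $h\in G_0$. Let $P$ be the orthogonal projection in $\clX$ onto $W$, and let $Q=1-P$. Since $\Pi$ is bounded in $\clX$, it suffices to prove that $\|Q(ce^{i\lambda\theta\cdot x})\|=\negl$.

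\begin{lemma}\label{L:comm}
For $h\in G_0$ the operator $Q$ preserves the domain $\mathrm D(L_h)$, and
\[
\|L_hQv-QL_hv\|\le C\|Qv\|,\qquad v\in\mathrm D(L_h),
\]
with $C$ depending only on $\Omega$, $m$, and $|h|_{\clC^{m+2}}$.
\end{lemma}
\begin{proof}
Write $L=L_h$. The operator $h\cdot\nabla$ is skew-symmetric in $L^2$, and its commutator with $\p^\alpha$ has order $|\alpha|$. Hence $(Lv,w)_\clX+(v,Lw)_\clX=(Sv,w)_\clX$ on the core $\clC^\infty$, with $S$ self-adjoint and $\|S\|\le C|h|_{\clC^{m+2}}$. The group generated by $L-S/2$ is therefore unitary, so $-L^*=L-S$.

By invariance, $Qe^{\sigma L}P=0$ for all real $\sigma$. Taking adjoints gives $Pe^{\sigma(L-S)}Q=0$. Thus
\[
e^{\sigma L}Q-Qe^{\sigma L}=Pe^{\sigma L}Q=P\bigl(e^{\sigma L}-e^{\sigma(L-S)}\bigr)Q=P\int_0^\sigma e^{(\sigma-s)L}Se^{s(L-S)}\,\rmd s\;Q.
\]
Apply this to $v$, divide by $\sigma$, and let $\sigma\to0$. We obtain $Qv\in\mathrm D(L)$ and $LQv-QLv=PSQv$.
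\end{proof}

\subsection{Wave packets}
For a profile $a$ in the Schwartz space $\clS=\clS(\R^d,\C^d)$ and $z=(x_0,\theta)$, let
\[
T_za(x)=\lambda^{d/4}e^{i\lambda\theta\cdot(x-x_0)}a\bigl(\lambda^{1/2}(x-x_0)\bigr).
\]
From now on, estimates are uniform for $z$ in compact subsets of $\Omega\times(\R^d\setminus\{0\})$ and $a$ in bounded subsets of $\clS$. By $a_1$ we denote any profile that may depend on all parameters but stays in a bounded subset of $\clS$. Clearly $\|T_za\|=O(\lambda^n)$.

\begin{lemma}\label{L:calc}
If $c$ stays bounded in $\clC^\infty$ and vanishes to order $j$ at $x_0$, then $c\,T_za=\lambda^{-j/2}T_za_1$. For $g\in\clV$ there is a smooth matrix function $r_g(z)$ such that, in every Sobolev norm,
\[
R_gT_za=T_z\bigl(r_g(z)a+\lambda^{-1/2}a_1\bigr)+\negl.
\]
\end{lemma}
See Appendix~\ref{A:calc} for the proof.

We use the separating property in the following form. There is a ball $\clO_*\Subset\Omega$ centered at $x_*$ such that, for $x_0\in\clO_*$, the map $g\mapsto(g(x_0),Dg(x_0))\in\R^d\times\mathfrak{sl}_d$ has a uniformly bounded right inverse, and
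\begin{equation}\label{sep}
\begin{gathered}
\text{for all $x\in\Omega$ and $b\in\R^d$ there is $g\in\clG^0$, with coefficients at most $C|b|$,}\\
\text{such that}\quad g(x)=0\quad\text{and}\quad g(x_0)=|x-x_0|\,b.
\end{gathered}
\end{equation}
Indeed, let $x\ne x_0$ be both close to $x_*$, and let $e=(x_0-x)/|x_0-x|$. The map $g\mapsto\bigl(g(x),\frac{g(x_0)-g(x)}{|x_0-x|}\bigr)$ is close to $g\mapsto(g(x_*),Dg(x_*)e)$. The latter is onto $\R^{2d}$, uniformly in the unit vector $e$, by (S1). For $x$ outside a neighborhood of $x_*$ we use (S2) and compactness, and shrink $\clO_*$. This argument also shows that (S1) implies (S2) for $x$ near $x_*$, and that all these properties persist, with uniform constants, under small $\clC^2$ perturbations of $G_0$.

Let $z=(x_0,\theta)$ with $x_0\in\clO_*$. For $g\in\clG^0+i\clG^0$ define the following operators, which are linear in $g$:
\[
Y_g=g\cdot\nabla-i\lambda\theta\cdot g(x_0),\qquad Z_g=Y_g+R_g=L_g-i\lambda\theta\cdot g(x_0).
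\]
Choose $g_1,\dots,g_d\in\clG^0+i\clG^0$, locally bounded in $z$, such that
\begin{equation}\label{gk}
g_k(x_0)=\bfe_k,\qquad i\,Dg_k(x_0)^\top\theta=\bfe_k.
\end{equation}
Let $\Gamma_z=\{\gamma_zb\mid b\in\C^d\}\subset\clX$. The next lemma says that these operators characterize $\Gamma_z$.

\begin{lemma}\label{L:local}
Let $z$ range in a compact subset of $\clO_*\times(\R^d\setminus\{0\})$, and let $\lambda$ be large. Every $w\in\bigcap_{h\in G_0}\mathrm D(L_h)$ satisfies $\dist_\clX(w,\Gamma_z)\le C\clN(w)$, where
\[
\clN(w)=\lambda^{-1/2}\sum_{k=1}^d\|Z_{g_k}w\|+\lambda^{-3/4}\sum_{h\in G_0}\|Z_hw\|+\lambda^{-1/2}\|w\|.
\]
\end{lemma}
\begin{proof}
The fields in $G_0$ span $\R^d$ at each point of $\Omega$, so $w\in W^{n+1,2}_{\rm loc}(\Omega)$. Fix $|\alpha|\le n$ and put $F=\p^\alpha w$. Then $|Y_gF|_{L^2}\le\|Z_gw\|+C\|w\|$ for bounded $g$. Let $\mu=\sum_{h\in G_0}|Y_hF|_{L^2}$.

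Given $x\in\Omega$, the field $g$ from \eqref{sep} with $b=\theta$ satisfies $Y_gF(x)=-i\lambda|\theta|^2|x-x_0|F(x)$. Given $x\in\clO_*$, a bounded $g\in\clG^0$ with $g(x)=\bfe_k$ satisfies $Y_gF(x)=(\p_k-i\lambda\theta_k)F(x)+O(\lambda|x-x_0|)F(x)$. In both cases $|Y_gF(x)|\le C\sum_h|Y_hF(x)|$. Integration in $x$ gives
\begin{equation}\label{moments}
\lambda\bigl||x-x_0|F\bigr|_{L^2}+|(\nabla-i\lambda\theta)F|_{L^2(\clO_*)}\le C\mu.
\end{equation}

Let $\mathfrak a_k=\p_k-i\lambda\theta_k+\lambda(x-x_0)_k$. These are the annihilation operators of a harmonic oscillator with ground state $\gamma_z$. Hence, for compactly supported $\phi\in W^{1,2}(\R^d)$,
\[
2\lambda\dist_{L^2(\R^d)}(\phi,\C\gamma_z)^2\le{\textstyle\sum_k}|\mathfrak a_k\phi|_{L^2(\R^d)}^2.
\]
By \eqref{gk},
\[
Y_{g_k}=\mathfrak a_k+O(|x-x_0|)\cdot(\nabla-i\lambda\theta)+O(\lambda|x-x_0|^2).
\]
Let $\chi$ be a cutoff at the scale $\lambda^{-1/4}$ around $x_0$. From \eqref{moments} we get
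\[
|(1-\chi)F|_{L^2}\le C\lambda^{-3/4}\mu,\qquad|\mathfrak a_k(\chi F)|_{L^2}\le|Y_{g_k}F|_{L^2}+C\lambda^{-1/4}\mu.
\]
Since $|\gamma_z|_{L^2}=1+\negl$, it follows that
\begin{equation}\label{each}
|\p^\alpha w-c_\alpha\gamma_z|_{L^2}\le C\clN(w),\qquad c_\alpha=\int_\Omega\p^\alpha w\,\overline{\gamma_z}\,\rmd x.
\end{equation}

It remains to relate the vectors $c_\alpha$. Choose $|\beta|=n$ with $|\theta^\beta|\ge(|\theta|/\sqrt d)^n$. In $L^2$ we have $\p^\alpha(\chi\gamma_z)=(i\lambda\theta)^\alpha\gamma_z+O(\lambda^{n-1/2})$, and the same without $\chi$. Insert this in
\[
\int_\Omega\p^\alpha w\,\overline{\p^\beta(\chi\gamma_z)}\,\rmd x=(-1)^{|\alpha|+|\beta|}\int_\Omega\p^\beta w\,\overline{\p^\alpha(\chi\gamma_z)}\,\rmd x.
\]
We find $(i\lambda\theta)^\beta c_\alpha=(i\lambda\theta)^\alpha c_\beta+O(\lambda^{n-1/2}\|w\|)$. The vector $b=c_\beta/(i\lambda\theta)^\beta$ thus satisfies $|b|\le C\lambda^{-n}\|w\|$ and $c_\alpha=(i\lambda\theta)^\alpha b+O(\lambda^{-1/2}\|w\|)$. With \eqref{each}, this gives $\|w-\gamma_zb\|\le C\clN(w)$.
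\end{proof}

\subsection{From one frequency to all frequencies}
Let $\kappa(z,\lambda)\in[0,1]$ be the norm of the restriction of $Q$ to $\Gamma_z$. It is continuous in $(z,\lambda)$.

Let $v=\gamma_zb$ with $|b|=1$, and let $v'$ be the orthogonal projection of $Qv$ onto $\Gamma_z$. From $Qv=Qv'+Q(Qv-v')$ and $\|v'\|\le\|Qv\|$ we get $(1-\kappa)\|Qv\|\le\dist(Qv,\Gamma_z)$. Lemmas~\ref{L:comm} and~\ref{L:local} then give the key inequality
\begin{equation}\label{key}
(1-\kappa)\|Qv\|\le C\Bigl(\lambda^{-1/2}\sum_k\|QZ_{g_k}v\|+\lambda^{-3/4}\sum_{h\in G_0}\|QZ_hv\|+\lambda^{-1/2}\|Qv\|\Bigr).
\end{equation}
We compute
\begin{equation}\label{pg}
Z_gv=\lambda p_gv+R_gv,\qquad p_g(x)=i\theta\cdot(g(x)-g(x_0))-g(x)\cdot(x-x_0).
\end{equation}
The function $p_g$ vanishes at $x_0$, and it does so to second order if $g=g_k$. Hence $\|Z_{g_k}v\|\le C\|v\|$ and $\|Z_hv\|\le C\lambda^{1/2}\|v\|$. So \eqref{key} yields $\kappa(1-\kappa)\le C\lambda^{-1/4}$. In particular,
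\begin{equation}\label{gap}
\kappa(z,\lambda)\ne\tfrac12\quad\text{for large $\lambda$, uniformly for $z$ in compact subsets of }\clO_*\times(\R^d\setminus\{0\}).
\end{equation}

At $z=z_*$ we have $\|\gamma_{z_*}b\|=\lambda^n(1+o(1))|b|$ and, in $\clX$,
\[
v_j^\lambda=\gamma_{z_*}\bfe_j+O(\lambda^{n-1/2}),\qquad(i\lambda)^{-1}\nabla\gamma_{z_*}=\gamma_{z_*}\bfe_d+O(\lambda^{n-1/2}).
\]
Since $W$ contains $\clE^\infty$ and the gradients, the inequalities in (T1) imply $\kappa(z_*,\lambda)\le\frac14\sqrt{d-1}+o(1)$. We choose $\lambda_0$ so that, for $\lambda\ge\lambda_0$, this bound is less than $\frac12$ and \eqref{gap} holds at $z_*$. The constants used so far depend on $G_0$ only through its $\clC^{m+2}$ norms and the constants of separation. This proves the last assertion of Theorem~\ref{T:crit}.

By (T1), $\kappa(z_*,\lambda)<\frac12$ for one $\lambda\ge\lambda_0$. By continuity this holds for all $\lambda\ge\lambda_0$. As $d\ge2$, each compact subset of $\clO_*\times(\R^d\setminus\{0\})$ lies in a connected compact subset that contains $z_*$. Using \eqref{gap} again, we conclude that
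\begin{equation}\label{half}
\kappa(z,\lambda)<\tfrac12\quad\text{for large $\lambda$, uniformly for $z$ in compact subsets of }\clO_*\times(\R^d\setminus\{0\}).
\end{equation}

\subsection{Rapid decay}
We say that an open set $\clO\subset\Omega$ has \emph{order} $s\in\R$ if $\|QT_za\|=O(\lambda^s)$, uniformly for $z$ in compact subsets of $\clO\times(\R^d\setminus\{0\})$ and $a$ in bounded subsets of $\clS$. Every open set has order $n$, and a union of sets of order $s$ has order $s$.

\begin{lemma}\label{L:ball}
The ball $\clO_*$ has every order.
\end{lemma}
\begin{proof}
Suppose that it has order $s$. By \eqref{pg} and Lemma~\ref{L:calc}, both $Z_{g_k}v$ and $\lambda^{-1/2}Z_hv$ have the form $T_za_1+\negl$. So \eqref{key} and \eqref{half} give $\|Q\gamma_zb\|=O(\lambda^{s-1/4})|b|$.

By the inversion formula for the windowed Fourier transform, a general profile is
\[
a(\xi)=\iint e^{i\omega\cdot(\xi-\xi')-|\xi-\xi'|^2/2}\,\tilde a(\xi',\omega)\,\rmd\xi'\rmd\omega,
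\]
with $\tilde a$ bounded in $\clS(\R^{2d},\C^d)$. Up to a factor of constant modulus, $T_z$ maps the integrand to $\gamma_{z'}\tilde a(\xi',\omega)$, where $z'=z+\lambda^{-1/2}(\xi',\omega)$. The region $|(\xi',\omega)|\le\lambda^{1/4}$ contributes $O(\lambda^{s-1/4})$ to $\|QT_za\|$, and its complement contributes $\negl$. Hence $\clO_*$ has order $s-\frac14$, and we iterate.
\end{proof}

\begin{lemma}\label{L:all}
The domain $\Omega$ has every order.
\end{lemma}
\begin{proof}
Let $\clO\supset\clO_*$ be the largest open set having every order. Let $\varphi_t$ be the flow of some $h\in G_0$, and suppose that $\clO'=\bigcup_{t\in\R}\varphi_t(\clO)$ has order $s$. Fix $\tau\in\R$. Let $z(t)=(x(t),\theta(t))$ and $a(t)$ solve
\begin{gather*}
\dot x=h(x),\qquad\dot\theta=-Dh(x)^\top\theta,\\
\p_ta+(Dh(x(t))\xi)\cdot\nabla_\xi a+\tfrac i2\bigl(\theta(t)\cdot D^2h(x(t))[\xi,\xi]\bigr)a+r_h(z(t))a=0,
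\end{gather*}
with data prescribed at $t=\tau$ and $x(\tau)\in\varphi_\tau(\clO)$. The profile $a(t)$ is obtained from $a(\tau)$ by a linear change of variables, a real quadratic phase, and a constant matrix. So it stays bounded in $\clS$ for $t$ between $0$ and $\tau$.

Put $w(t)=T_{z(t)}a(t)$. Taylor expansion of $h$ at $x(t)$ and Lemma~\ref{L:calc} give
\[
\dot w+L_hw=\lambda^{-1/2}T_{z(t)}a_1+\negl.
\]
Since $Qe^{tL_h}=Qe^{tL_h}Q$, the Duhamel formula yields
\[
\|Qw(\tau)\|\le C\|Qw(0)\|+O(\lambda^{s-1/2})=O(\lambda^{s-1/2}),
\]
where we used $x(0)\in\clO$. Hence $\clO'$ has order $s-\frac12$, and by iteration $\clO'=\clO$.

Thus $\clO$ is invariant under the flows of all $h\in G_0$. These fields span $\R^d$ at each point of $\Omega$, so the orbits of the group generated by their flows are open. As $\Omega$ is connected, $\clO=\Omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:high}]
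Take $\phi\in\clC_c^\infty(\R^d)$ with $\int\phi=1$, and apply Lemma~\ref{L:all} to
\[
c\,e^{i\lambda\theta\cdot x}=\lambda^{d/4}\int e^{i\lambda\theta\cdot x_0}\,T_{(x_0,\theta)}\bigl[\phi\,c(x_0+\lambda^{-1/2}\,\cdot\,)\bigr]\,\rmd x_0.\qedhere
\]
\end{proof}

\subsection{From high to low frequencies}
Let $c\in\clC_c^\infty(\Omega,\R)$, and let $b\perp\theta$ be unit vectors. The field
\[
v_\lambda=\sqrt2\,\lambda^{-1}\diver\bigl(c\sin(\lambda\theta\cdot x)\,b\wedge\theta\bigr)=\sqrt2\,cb\cos(\lambda\theta\cdot x)+\sqrt2\,\lambda^{-1}c_1\sin(\lambda\theta\cdot x),
\]
with $c_1=(b\wedge\theta)\nabla c$, belongs to $\clV$. By Proposition~\ref{P:high} there is $w_\lambda\in\clW$ with $w_\lambda-v_\lambda=\negl$ in $W^{m+1,2}$. Thus $B(w_\lambda,w_\lambda)=\Pi\diver(v_\lambda\otimes v_\lambda)+\negl$ in $W^{m,2}$.

The tensor $v_\lambda\otimes v_\lambda$ equals $c^2b\otimes b+\lambda^{-2}c_1\otimes c_1$ plus terms of the form $\lambda^{-j}\Sigma(x)e^{\pm2i\lambda\theta\cdot x}$, with $\Sigma\in\clC_c^\infty(\Omega)$. By Proposition~\ref{P:high} again, the contribution of the latter is $\negl$ modulo $\clW$. We know that $-B(w_\lambda,w_\lambda)\in\clK$, that $\clK+\clW\subset\clK$, and that $\clK$ is closed. Therefore
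\[
-\Pi\diver(c^2b\otimes b)\in\clK.
\]
When $b$ runs over an orthonormal basis, these vectors add up to $-\Pi\nabla(c^2)=0$. So each of them is in $\clW$. By polarization in $c$ and in $b$,
\begin{equation}\label{stress}
\clY_0\coloneqq\{\Pi\diver\Sigma\mid\Sigma\in\clC_c^\infty(\Omega,\R^{d\times d})\text{ symmetric}\}\subset\clW.
\end{equation}

The dual of $H\cap L^4$ consists of the solenoidal fields in $L^{4/3}$ with zero normal trace. If such a field annihilates $\clW$, its symmetric gradient vanishes by \eqref{stress}. It is then a rigid motion in $H$, and it is zero by (T2). Hence $\clW$ is dense in $H\cap L^4$.

\subsection{Conclusion}\label{sS:concl}
In cases (D) and (L), density gives $(t,y)\rto(t,y')$ for all $y,y'\in X$. The lifespan of the free solution issued from $(t,0)$ is bounded below for $t\in[0,T]$. Returning to the state $0$ finitely many times, we get $(0,y_0)\rto(T-\tau,\ya)$ for each $\tau\in(0,T)$.

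For small $\tau$, the free solution issued from $(T-\tau,\ya)$ satisfies $|y(T)-\ya|_V<\varepsilon$. So do the free solutions issued from all nearby points of $\R\times X$. This gives a piecewise continuous control that vanishes near $T$. By Lemma~\ref{L:stab} we may replace it by a smooth one.

In case (E), let $\hat y$ be the uncontrolled solution. Choose $w\in\clW$ with $|\hat y(T)+w-\ya|_H<\varepsilon/2$. We have $(0,y_0)\rto(T-\tau,\hat y(T-\tau)+w)$, and the preceding argument brings $y(T)$ arbitrarily close to $\hat y(T)+w$ in $W^{m,2}$. Theorem~\ref{T:crit} is proved.\qed

\section{Proofs of Theorems~\ref{T:modes}, \ref{T:generic}, and~\ref{T:sobolev}}\label{S:appl}

\subsection{Auxiliary results}
\begin{lemma}\label{L:segment}
Let $(\Phi_k)\subset\clV$ and $\ell=0$, or $(\Phi_k)\subset\VD$ and $\ell=1$. Let $\clM$ be the set of smooth fields in the $W^{m+1,2}$-closure of their span. Assume that
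\begin{itemize}
\item[\rm(i)] $\clM$ contains each element of $\clV$ that is compactly supported in a ball contained in $\Omega$;
\item[\rm(ii)] $\{\Lambda_\ell g(x)\mid g\in\clM\}=\R^d$ for each $x\in\p\Omega$.
\end{itemize}
Then some initial segment $G_0$ is separating, and $E=\{\Phi_1,\dots,\Phi_N\}$ satisfies {\rm(T1)} and {\rm(T2)} for all large $N$.
\end{lemma}
\begin{proof}
The maps in (S1) and (S2) are onto when defined on $\clM$, and they are continuous because $W^{m+1,2}\subset\clC^2$. So each of them is onto on the span of some initial segment. Now (S1) implies (S2) near $x_*$, and (S2) is an open condition in $x$. By compactness, one initial segment $G_0$ is separating. The test fields with $\lambda=\lambda_0(\Omega,m,G_0)$ lie in $\clM+i\clM$, which gives (T1) for large $N$.

A nonzero rigid motion in $H$ is not a translation, so it is not orthogonal to all the fields $(\bfe_i\p_j-\bfe_j\p_i)\chi_*\in\clM$. The rigid motions form a finite-dimensional space, so (T2) holds for large $N$.
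\end{proof}

Let $\nabla_\p$ and $\Delta_\p$ be the gradient and the Laplacian of $\p\Omega$.
\begin{lemma}\label{L:pot}
For $c\in\clC^\infty(\p\Omega)$ there are $p_c\in\clC^\infty$ and a flat field $q_c$ such that $v_c=\nabla p_c-q_c\in\clV$. On $\p\Omega$ we have
\[
v_c=\nabla_\p c,\qquad\Lambda_0v_c=\nabla_\p c+(\Delta_\p c)\bfn,
\]
and each derivative of $p_c$ of order $k$ is a tangential differential operator of order at most $k$ applied to $c$. If $c$ is supported in a small ball centered on $\p\Omega$, we can take $v_c=0$ outside this ball.
\end{lemma}
See Appendix~\ref{A:pot} for the proof.

\subsection{Proof of Theorem~\ref{T:modes}}
By Theorem~\ref{T:crit} it suffices to check (i) and (ii) of Lemma~\ref{L:segment}, with $m=3$. For the slip modes the extra actuator is zero, and if $d=2$ they satisfy the Lions condition.

(a) Let $v\in\clV$ vanish outside a ball $\mathbb B$ that is contained in $\Omega$, or is small and centered on $\p\Omega$. Assume that $\curl v$ is flat. We claim that $v\in\clM$.

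If $d=2$, then $v=\nabla^\perp\psi$, where $\psi$ vanishes on $\p\Omega$ and outside $\mathbb B$, and $\Delta\psi$ is flat. So $\psi$ is in the domain of every power of the Dirichlet Laplacian. If $d=3$, all the fields $\curl^kv$ are in $H$ and vanish outside $\mathbb B$. They are in $H_\Sigma$, because a curl-free field is a gradient in $\Omega\cap\mathbb B$. So $v$ is in the domain of every power of $\curl$. In both cases elliptic regularity shows that the eigenfunction expansion of $v$ converges in $\clC^\infty$, which proves the claim.

The claim gives (i). Applied to the fields $v_c$ it gives (ii), since $\nabla_\p c(x)$ and $\Delta_\p c(x)$ can be prescribed.

(b) We have $\clV\cap\mathrm D(A^2)\subset\clM$, which gives (i). Let $a$ be a smooth field supported near $\p\Omega$, with $a\cdot\nabla\rho=0$. For $k\in\{1,2\}$ put $\mathsf E_ka=\frac1{k+1}\diver(\rho^{k+1}a\wedge\nabla\rho)$. This field is in $\VD$, and
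\[
\mathsf E_ka\in\rho^ka+\rho^{k+1}\clC^\infty,\qquad\bfn\cdot\mathsf E_ka=\tfrac1{k+1}\rho^{k+1}\diver a.
\]
On $\p\Omega$ we therefore have
\[
\Lambda_1\mathsf E_1a=a+\tfrac12(\diver a)\bfn,\qquad\Lambda_1\mathsf E_2a=0,\qquad\Delta\mathsf E_2a=2a.
\]
In particular $\Delta\mathsf E_2a\in H$, so $A\mathsf E_2a=-\Delta\mathsf E_2a$. Given $a$, choose $a'$ with $2a'=A\mathsf E_1a$ on $\p\Omega$. This is possible because $A\mathsf E_1a$ is tangent. For $g=\mathsf E_1a+\mathsf E_2a'$ the field $Ag$ vanishes on $\p\Omega$, so $g\in\mathrm D(A^2)$. The tangent vector $a(x)$ and the number $\diver a(x)$ can be prescribed, and (ii) follows.\qed

\subsection{Proof of Theorem~\ref{T:generic}}
Let $m=3$, $\ell=1$, and $N'=N-d+1$. Then $N'\ge3d$ and $N'\ge d^2+d-1$. For $E=(h_1,\dots,h_N)$ we take $G_0=(h_1,\dots,h_{N'})$. The hypotheses of Theorem~\ref{T:crit} are stable under small $\clC^\infty$ perturbations of $E$: the number $\lambda_0$ is locally uniform, and (T1) is a strict inequality that involves finitely many products $\clB(h_{i_1})\cdots\clB(h_{i_k})h_i$. It remains to prove density.

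Let $\mathcal F$ be the span of finitely many no-slip modes satisfying (S1), (S2), and (T2). Replace $G_0$ by $G_0+\mathbf g$, with $\mathbf g\in\mathcal F^{N'}$. Each of (S1) and (T2) follows from the surjectivity of a matrix with $N'$ columns and at most $N'$ rows. This matrix depends affinely and surjectively on $\mathbf g$, so both conditions hold for almost every $\mathbf g$.

For (S2) we have a $2d\times N'$ matrix, smooth in $x$ and again affine and surjective in $\mathbf g$. The matrices of rank less than $2d$ form finitely many manifolds of codimension at least $N'-2d+1>d$. So the bad pairs $(x,\mathbf g)$ lie in manifolds of dimension less than $\dim\mathcal F^{N'}$, and their projection has measure zero. Thus, after an arbitrarily small perturbation, $G_0$ is separating and satisfies (T2).

Fix such a $G_0$, and $h\in G_0$ with $c=h(x_*)\cdot\bfe_d\ne0$. By Lemma~\ref{L:calc}, $L_hT_{z_*}a=\lambda T_{z_*}(ica+\lambda^{-1/2}a_1)+\negl$. Hence, for each $k$,
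\[
\clB(h)^kv_j^\lambda=(ic\lambda)^k\bigl(v_j^\lambda+O(\lambda^{7/2})\bigr)\quad\text{in }W^{4,2}.
\]
Replace $h_{N'+j}$ by $\tilde h_j=h_{N'+j}+2\lambda^{-k}\operatorname{Re}v_j^\lambda$, for $j\le d-1$. The perturbation tends to $0$ in $\clC^{k-1}$ as $\lambda\to\infty$. Using also the conjugate of the last formula, we find
\[
\tfrac12(ic)^{-k-1}\lambda^{-1}\bigl(\clB(h)+ic\lambda\bigr)\clB(h)^k\tilde h_j=v_j^\lambda+O(\lambda^{7/2}).
\]
The left-hand side is in $\clE^\infty+i\clE^\infty$, so (T1) holds for large $\lambda$. Since $k$ is arbitrary, this proves density.\qed

\subsection{Proof of Theorem~\ref{T:sobolev}}
By Lemmas~\ref{L:segment} and~\ref{L:pot}, the results of Sections~\ref{S:fast} and~\ref{S:high} apply to $E_N$ for large $N$. For $N\ge N_1$, \eqref{inv} and \eqref{stress} show that $\clW$ contains $E_N$ and
\[
\clY=\clY_0+{\textstyle\sum_{h\in E_{N_1}}}\clB(h)\clY_0.
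\]
We show that, for a suitable $N_1$, the closure $\overline\clY$ has finite codimension in $H\cap W^{m,2}$. Then $\overline\clY+\linspan E_N$ is the whole space for large $N$. Hence $\clW=\clV$, and the argument given for (D) in Section~\ref{sS:concl} applies, with $W^{m,2}$ in place of $V$.

\emph{Reduction to the boundary.} The closure in $W_0^{k,2}$ of the fields $\diver\Sigma$ in \eqref{stress} has finite codimension, since its annihilator consists of rigid motions. So, adding a finite-dimensional space to $\overline\clY$, we obtain a closed space $\clY'$ containing $\Pi W_0^{m,2}$ and $\clB(h)\Pi W_0^{m+1,2}$ for all $h\in E_{N_1}$.

For a smooth field $v$ let $jv=(\p_\bfn^kv|_{\p\Omega})_{0\le k<m}$, and put
\[
\clJ=\{jv\mid v\in\clC^\infty,\ \Pi v\in\clY'\}.
\]
If $jv=0$, then $v\in W_0^{m,2}$. Hence each $v\in\clV$ with $jv\in\clJ$ is in $\clY'$. It thus suffices to show that $\clJ$ has finite codimension in $\clC^\infty(\p\Omega)^{dm}$.

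\emph{Elements of $\clJ$.} Write $\mathsf Cv=Dv-(Dv)^\top$, so that $\clB(h)v=\Pi((\mathsf Ch)v+(\mathsf Cv)h)$. In Lemma~\ref{L:pot} we have $v_c=-\Pi q_c$, and $\mathsf Cv_c$ is flat. Therefore
\begin{equation}\label{jets}
j\bigl((\mathsf Ch)\nabla p_c\bigr)\in\clJ\quad\text{for all }c\in\clC^\infty(\p\Omega)
\end{equation}
and all $h\in E_{N_1}$. We extend \eqref{jets} to every smooth field $h$.

Let $Jh=(\p^\beta\mathsf Ch|_{\p\Omega})_{|\beta|\le2m}$. The values $Jh(x)$, $h\in\clC^\infty$, form a finite-dimensional space that does not depend on $x$. Since $\mathsf C\Pi h=\mathsf Ch$, density and compactness give $N_1$ such that the vectors $J\Phi_k(x)$, $k\le N_1$, span this space at every $x\in\p\Omega$. So any smooth $h$ satisfies $Jh=\sum_{k\le N_1}c_kJ\Phi_k$, with $c_k\in\clC^\infty(\p\Omega)$.

By Lemma~\ref{L:pot}, the expression in \eqref{jets} is a sum of products of derivatives of $\mathsf Ch$ with tangential derivatives of $c$. Use repeatedly the identity $\phi\,\tau c=\tau(\phi c)-(\tau\phi)c$, for vector fields $\tau$ on $\p\Omega$. The expression takes the form $\mathcal P(c\,Jh)$, where $\mathcal P$ is a linear differential operator on $\p\Omega$ independent of $c$ and $h$. Hence
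\[
j\bigl((\mathsf Ch)\nabla p_c\bigr)={\textstyle\sum_{k\le N_1}}\,j\bigl((\mathsf C\Phi_k)\nabla p_{cc_k}\bigr)\in\clJ.
\]

\emph{Ellipticity.} Let $w_i=\nabla p_c$ with $c=x_i|_{\p\Omega}$, and put
\[
\mathcal L_ih=(w_i\cdot\nabla)h+(Dw_i)^\top h=(\mathsf Ch)w_i+\nabla(h\cdot w_i).
\]
We have shown that $j(\mathcal L_ih)\in\clJ$ for all smooth $h$. As $w_i$ is tangent to $\p\Omega$, the operator $\sum_i\mathcal L_i^2$ preserves each space $\rho^k\clC^\infty$. On the quotient $\rho^k\clC^\infty/\rho^{k+1}\clC^\infty\simeq\clC^\infty(\p\Omega)^d$ it acts with principal part $\Delta_\p$, so its range there has finite codimension. Taking $k=0,\dots,m-1$, we see that $\clJ$ has finite codimension.\qed

\section{Final remarks}\label{S:final}

\subsection{On the extra actuator}
The force $\sum_hB(h,h)$ is used only to obtain \eqref{inv}. We do not know whether it can be dropped in Theorem~\ref{T:modes}(b) or in Theorem~\ref{T:sobolev}. The slip modes do not need it, but our proof of Lemma~\ref{L:return} in case (D) requires $h$ to vanish on $\p\Omega$.

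\subsection{On saturating sets}
We have not shown that $\clE^\infty$ is dense. The proof uses the groups $e^{\sigma\clB(h)}$ and one averaging step instead. So the existence of a set that is saturating in the algebraic sense of \cite{Shi06}, under no-slip conditions, is left open, although it is no longer needed for approximate controllability.

\subsection{On the number of modes and on the norms}
The number $N_0$ comes from compactness arguments, and it would be interesting to bound it in terms of the geometry of $\Omega$. The norm of $H$ in Theorem~\ref{T:modes}(a) cannot be replaced by that of $W^{m,2}$. For instance, if $d=2$, $\nu=0$, and $f=0$, the vorticity on $\p\Omega$ is merely transported, because $\curl s_k$ vanishes there.

\appendix
\section{Proofs of auxiliary results}

\subsection{Proof of Lemma~\ref{L:stab}}\label{A:stab}
Let $r=y_n-\bar y_n$. In case (E), $r$ has no jumps and $\dot r+B(y_n,r)+B(r,\bar y_n)=-\epsilon_n$, where $\epsilon_n$ is the error. The gradient part $\nabla q$ of $(y_n\cdot\nabla)r$ solves $\Delta q=\operatorname{tr}(Dy_nDr)$, $\p_\bfn q=-r\cdot(y_n\cdot\nabla)\bfn$. So $|\nabla q|_{W^{m,2}}\le C|y_n|_{W^{m,2}}|r|_{W^{m,2}}$. The usual energy estimate gives
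\[
\tfrac{\rmd}{\rmd t}|r|_{W^{m,2}}\le C\bigl(|\bar y_n|_{W^{m+1,2}}+|r|_{W^{m,2}}\bigr)|r|_{W^{m,2}}+|\epsilon_n|_{W^{m,2}}.
\]
In the viscous cases we have $\mathrm D((1+A)^{3/8})\subset L^4$. Hence, for $0<t\le T$,
\begin{equation}\label{smooth}
|e^{-\nu tA}|_{V'\to X}\le Ct^{-7/8},\qquad\text{while}\qquad|B(y,v)|_{V'}\le C|y|_{L^4}|v|_{L^4}.
\end{equation}
Thus $|r(t)|_X\le o(1)+C\int^t(t-s)^{-7/8}(1+|r|_X)|r|_X\,\rmd s$. In all cases we apply the Gronwall inequality, or its singular version, on the interval where $|r|_X\le1$.\qed

\subsection{Proof of Lemma~\ref{L:return}}\label{A:return}
Write $y(t_0+\delta s)=\delta^{-1}\alpha(s)h+v(s)$, for $s\in[0,1]$. Then $v(0)=y_0$ and
\begin{equation}\label{scaled}
\p_sv+\alpha\clB(h)v+\nu\alpha Ah+\delta\bigl(\nu Av+B(v,v)-f\bigr)=0.
\end{equation}
For $\delta=0$ the solution is the smooth function $v^0(s)=\Psi_{\int_0^s\alpha}\,y_0$. We must prove that $v(1)\to v^0(1)$ in $X$.

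\emph{Case} (E). Apply Lemma~\ref{L:stab} to $\bar y=\delta^{-1}\alpha h+v^0$. Its error is bounded, on an interval of length $\delta$.

\emph{Case} (L). The solution is global. Its vorticity $\omega=\curl v$ vanishes on $\p\Omega$ and solves
\[
\p_s\omega+(\alpha h+\delta v)\cdot\nabla\omega-\delta\nu\Delta\omega=-\alpha v\cdot\nabla\curl h+O(1).
\]
The energy and enstrophy estimates bound $v$ in $W^{1,2}$, uniformly in $\delta$. Then $r=v-v^0$ satisfies $\frac{\rmd}{\rmd s}|r|_H^2\le C|r|_H^2+C\delta$. So $r\to0$ in $L^2$, and in $L^4$ by interpolation.

\emph{Case} (D). The trace of $v^0$ on $\p\Omega$ is tangent, and vanishes for $s$ near $0$. Extend it to a smooth field $a(s,x)$, supported where $\rho$ is the distance to $\p\Omega$, with $a\cdot\nabla\rho=0$ and $a=0$ for $s$ near $0$. With $x$ as a parameter, solve
\[
\p_sw=\nu\p_\zeta^2w\quad(\zeta>0),\qquad w|_{\zeta=0}=-a,\qquad w|_{s=0}=0.
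\]
The solution $w(s,x,\zeta)$ is smooth, decays rapidly in $\zeta$ with all its derivatives, and satisfies $w\cdot\nabla\rho=0$. Put $\Theta=\int_0^\zeta w$ and
\[
v^b=\sqrt\delta\,\diver\bigl(\Theta(s,x,\rho/\sqrt\delta)\wedge\nabla\rho\bigr)=(w+\sqrt\delta\,w_1)\big|_{\zeta=\rho/\sqrt\delta},\qquad w_1=\diver_x(\Theta\wedge\nabla\rho).
\]
The function $w_1$ is bounded with all its derivatives and vanishes at $\zeta=0$, and $\p_\zeta w_1$ decays rapidly. Thus $\bar v=v^0+v^b$ takes values in $\VD$. Moreover $|\bar v|\le C$, $|D\bar v|\le C\delta^{-1/2}$, and $v^b\to0$ in $L^4$.

We claim that $\bar v$ solves \eqref{scaled} with an error $O(\sqrt\delta)$ in $H$. By the equation for $w$, $(\p_s-\delta\nu\Delta)v^b=O(\sqrt\delta)$ pointwise. Since $h\in\VD$,
\[
|h|\le C\rho,\qquad|h\cdot\nabla\rho|\le C\rho^2,\qquad|Dh\,w|\le C\rho|w|.
\]
As $\rho=\sqrt\delta\,\zeta$, both $(h\cdot\nabla)v^b$ and $(v^b\cdot\nabla)h$ are $O(\sqrt\delta)$. So are $\delta\nu\Delta v^0$, $\delta(\bar v\cdot\nabla)\bar v$, and $\delta f$. This proves the claim.

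As long as the strong solution exists, $r=v-\bar v$ satisfies $r(0)=0$ and
\[
\p_sr+\alpha\clB(h)r+\delta\bigl(\nu Ar+\clB(\bar v)r+B(r,r)\bigr)=O(\sqrt\delta)\quad\text{in }H.
\]
Testing with $r$ gives $|r|_H\le C\sqrt\delta$. Next we test with $Ar$. Write $\clB(h)r=[h,r]+2B(r,h)$, with $[h,r]=(h\cdot\nabla)r-(r\cdot\nabla)h$. Since $h$ and $r$ vanish on $\p\Omega$, we have $[h,r]\in V$, and so
\[
|([h,r],Ar)_H|=|(D[h,r],Dr)_{L^2}|\le C|r|_V^2.
\]
Furthermore,
\[
|B(r,h)|_H\le C\sqrt\delta,\qquad|\clB(\bar v)r|_H\le C(1+|r|_V),\qquad|B(r,r)|_H\le C|r|_V^{3/2}|Ar|_H^{1/2}.
\]
By the Young inequality, the factors $|Ar|_H$ are absorbed by $\delta\nu|Ar|_H^2$. We arrive at
\[
\tfrac{\rmd}{\rmd s}|r|_V^2\le C\bigl(1+|r|_V^2+\delta|r|_V^6\bigr).
\]
For small $\delta$ the solution thus exists on $[0,1]$, and $r$ is bounded in $V\subset L^6$. As $r\to0$ in $L^2$, we conclude that $r\to0$ in $L^4$.\qed

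\subsection{Proof of Lemma~\ref{L:calc}}\label{A:calc}
Extend $c$ to a function in $\clC_c^\infty(\R^d)$. Each derivative of $\xi\mapsto\lambda^{j/2}c(x_0+\lambda^{-1/2}\xi)$ is bounded by $C(1+|\xi|)^j$. This gives the first assertion. The second one then follows from
\[
\Pi T_za=T_z\bigl(\pi(\theta)a+\lambda^{-1/2}a_1\bigr)+\negl,\qquad\pi(\theta)=1-|\theta|^{-2}\theta\otimes\theta.
\]
To prove this, take $\psi\in\clC_c^\infty(\R^d\setminus\{0\})$ equal to $1$ near the values of $\theta$ under consideration. Define $a'$ through its Fourier transform, $\widehat{a'}(\omega)=(\psi\pi)(\theta+\lambda^{-1/2}\omega)\hat a(\omega)$. Then $a'=\pi(\theta)a+\lambda^{-1/2}a_1$. The function $(1-\psi)(\theta+\lambda^{-1/2}\omega)\hat a(\omega)$ is $\negl$ in $\clS$, so $T_za-T_za'$ is a gradient up to $\negl$. The field $T_za'$ is solenoidal, and it is $\negl$ near $\p\Omega$ with all its derivatives. The estimates for the Neumann problem give $\Pi T_za'=T_za'+\negl$.\qed

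\subsection{Proof of Lemma~\ref{L:pot}}\label{A:pot}
The problem $\Delta p=0$, with $p=c$ and $\p_\bfn p=0$ on $\p\Omega$, has a unique formal power series solution $p=c-\frac12\rho^2\Delta_\p c+\cdots$. Its $k$th coefficient is a tangential differential operator of order at most $k$ applied to $c$. By Borel's lemma there is $p_c\in\clC^\infty$ with this Taylor series, supported as close to the support of $c$ as we wish. Then $\Delta p_c$ is flat and has zero mean.

Let $\Omega'$ be $\Omega$, or its intersection with the small ball. In a bounded Lipschitz domain the Bogovski\u\i\ operator is a right inverse of $\diver$ that maps the zero-mean functions of $W_0^{k,2}$ into $W_0^{k+1,2}$, for all $k$ \cite[Sect.~III.3]{Gal11}. Applied in $\Omega'$, it gives a flat $q_c$ with $\diver q_c=\Delta p_c$. The boundary values of $v_c$ and $\Lambda_0v_c$ are read from the series.\qed

\end{document}
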